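# Euler systems without a rank-one element, and the rank-two Beilinson–Flach Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the Euler system bound which does not need a Galois element with rank-one coinvariants. We use it to show that an unbounded Euler system with a local condition and the expected growth comes from a bounded Euler system of rank two. For Rankin–Selberg convolutions this constructs the rank-two Euler system predicted by Perrin-Riou and conjectured by Lei–Loeffler–Zerbes. We obtain signed Beilinson–Flach classes and one divisibility in the main conjectures of Kato and Pottharst. The results cover ordinary and non-ordinary primes and arbitrary nebentypus, including the product of two elliptic curves.

## 1. Introduction

### 1.1 Previous results

**The rank-one element.** The Euler system bounds of Rubin [Ru] and Mazur–Rubin [MR] assume that $T/(\tau-1)T$ has rank one for some $\tau\in G_{\mathbf Q(\mu_{p^\infty})}$. To our knowledge, so do all their extensions. These include the versions for Greenberg local conditions [KLZ], for Selmer complexes over Gorenstein rings [BB], and for Pottharst's local conditions [LZ25].

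For the convolution of two modular forms with $\varepsilon_f\varepsilon_g=1$, no such $\tau$ exists. Further obstructions are studied in [Lo, St]. The main-conjecture divisibilities of Kings–Loeffler–Zerbes [KLZ] (ordinary case) and Loeffler–Zerbes [LZ25] (non-ordinary case) therefore exclude every pair of forms with trivial character. The latter result holds over the distribution algebra, where $p$ is invertible, and it assumes that there are no local zeros.

**Higher rank.** Perrin-Riou [PR] predicts an Euler system of rank two for $f\otimes g$. The Beilinson–Flach classes have rank one, depend on a $p$-stabilisation, and are unbounded unless both forms are ordinary. Lei–Loeffler–Zerbes [LLZ14, §8] conjectured that they all come from one integral system of rank two. Büyükboduk–Lei–Loeffler–Venkat extended this conjecture to all weights, and also conjectured a factorisation into bounded signed classes [BLLV, Conjectures 3.5.1 and 5.3.1].

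The best previous result is [BLLV, Theorem A]. It gives a single rank-two class, at tame level 1 and with meromorphic coefficients, assuming that $\tau$ exists and that four $p$-adic $L$-functions are non-zero-divisors. Signed classes were known when one form varies in an ordinary CM family; see [BL] and the work of Wan and Sprung cited there.

We remove the hypothesis on $\tau$ and construct the rank-two system.

### 1.2 Notation

Let $p$ be odd. Let $E/\mathbf Q_p$ be finite, with integers $\mathcal O$ and uniformiser $\varpi$, and put $\operatorname{ord}p=1$. Let $T$ be a free $\mathcal O$-module of rank $d$ with a continuous $G_{\mathbf Q}$-action, unramified outside a finite set $\Sigma\ni p$. Put $V=T[1/p]$. We always assume:

> **(H)** $T/\varpi$ is absolutely irreducible, and some $\sigma\in G_{\mathbf Q(\mu_{p^\infty})}$ acts on $T$ as $-1$.

The letter $m$ denotes a squarefree integer prime to $\Sigma$. By linear disjointness, we may assume that $\sigma$ fixes every $\mu_m$.

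Let $\Gamma=\operatorname{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)$, with cyclotomic character $\chi$, and let $\gamma$ generate its pro-$p$ part. Put
$$\Delta_m=\operatorname{Gal}(\mathbf Q(\mu_m)/\mathbf Q),\quad \Delta=\varprojlim\Delta_m,\quad \Lambda=\mathcal O[[\Gamma]],\quad \Lambda_m=\Lambda[\Delta_m],\quad \Lambda_\infty=\Lambda[[\Delta]].$$
Let $\mathcal H\supset\Lambda$ be the algebra of locally analytic distributions on $\Gamma$. Galois groups act on modules over these rings by the inverse of the tautological character. Put
$$H_m=H^1(\mathbf Z[1/\Sigma m],T\otimes\Lambda_m),\qquad \mathbf H^2=\ker\Big(H^2(\mathbf Z[1/\Sigma],T\otimes\Lambda)\to\bigoplus_{\ell\in\Sigma\setminus p}H^2(\mathbf Q_\ell,T\otimes\Lambda)\Big).$$

Fix a sign $\pm$, and let $r\ge1$ be the rank of the $\mp$-eigenspace of complex conjugation on $T$. In each global group ring we keep only the factor on which complex conjugation is $\pm1$. When $r=d/2$ we treat both signs at once and discard nothing.

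An *Euler system of rank $i$* is a family $z_m\in\bigwedge^i_{\Lambda_m}H_m[1/p]$ satisfying
$$\operatorname{cor}z_{m\ell}=P_\ell\, z_m,\qquad P_\ell=\det\big(1-\sigma_\ell^{-1}\operatorname{Fr}_\ell^{-1}\mid T^*(1)\big)\in\Lambda_m .$$
Here $\sigma_\ell\in\Gamma\times\Delta_m$ is the image of the arithmetic Frobenius $\operatorname{Fr}_\ell$. The system is *integral* if each $z_m$ lies in Rubin's lattice. This means that $(\phi_1\wedge\dots\wedge\phi_i)(z_m)\in\Lambda_m$ for all $\phi_j\in\operatorname{Hom}(H_m,\Lambda_m)$.

In §2 we recall the *basic* Euler system $b$ of Burns and Sano. It is integral of rank $r$, and is defined algebraically by bases of the determinants of Selmer complexes.

### 1.3 Results

**Theorem A.** *Suppose $r=1$. Every integral Euler system $c$ of rank one equals $hb$ for a unique $h\in\Lambda_\infty$. On each component of $\Lambda$ where $c_1\ne0$, the module $\mathbf H^2$ is torsion and $\operatorname{char}\mathbf H^2$ divides $\operatorname{char}(H_1/\Lambda c_1)$.*

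This is the simplest case of Theorem 3.1, which allows any $r$ and a local condition at $p$.

Now suppose that $V$ is crystalline at $p$ with Hodge–Tate weights in $[0,w]$, where $\chi$ has weight 1. Suppose that no eigenvalue of $\varphi$ on $D_{\rm cris}(V)$ is a root of unity. Let $\eta:D_{\rm cris}(V)\to E$ satisfy $\eta\varphi=\alpha^{-1}\eta$ and $\eta(\operatorname{Fil}^0)\neq0$, scaled as in §4. Let $\mathcal L_\eta:H_m\to\mathcal H[\Delta_m]$ be the $\eta$-component of Perrin-Riou's regulator. We use the same symbol for contraction with this functional, which lowers rank by one.

**Theorem B.** *Suppose $r=2$. Let $c_m\in\mathcal H\otimes_\Lambda H_m$ satisfy the norm relations, be killed by $\mathcal L_\eta$, and have order of growth $\operatorname{ord}\alpha$ uniformly in $m$ (§4.2). Then $c=\mathcal L_\eta(hb)$ for a unique $h\in\Lambda_\infty[1/p]$.*

*Suppose moreover that $\alpha^nc_m(\theta)$ is integral for all $m$ and all characters $\theta$ of $\Gamma$ of conductor $p^n\ge p^2$. Then $\operatorname{ord}h\ge -w/(p-1)$.*

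For the application, let $p\ge5$. Let $f,g$ be newforms of weights $k\ge k'\ge2$ and levels prime to $p$. Assume that each Hecke polynomial at $p$ has distinct roots, lying in $E$. Let $T=T_f^*\otimes T_g^*$, with the lattices of [KLZ], which are generated by integral étale cohomology.

Suppose that neither form has CM and that $f$ is not Galois conjugate to a twist of $g$. Then (H) holds for all but finitely many $p$, by [Lo, Theorem 3.2.2].

A *refinement* is a pair $\boldsymbol\alpha=(\alpha_1,\alpha_2)$ of roots for $f$ and $g$ with $\operatorname{ord}\alpha_1<k-1$ and $\operatorname{ord}\alpha_2<k'-1$. There is always at least one, and there are four if both forms are non-ordinary. Each refinement determines a functional $\mathcal L_{\boldsymbol\alpha}$ and Beilinson–Flach classes $\mathrm{BF}^{\boldsymbol\alpha}_m$ (§5).

**Theorem C.** *Assume (H). There is a unique $h\in\Lambda_\infty[1/p]$ such that the rank-two Euler system $z=hb$ satisfies*
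$$\mathcal L_{\boldsymbol\alpha}(z_m)=\mathrm{BF}_m^{\boldsymbol\alpha}\qquad\text{for every $m$ and every refinement }\boldsymbol\alpha .$$
*One has $\operatorname{ord}h\ge-(k+k'-2)/(p-1)$. In particular, $z$ is integral if $p-1>e(E/\mathbf Q_p)(k+k'-2)$.*

No non-vanishing of $L$-functions is assumed, and the weights may be equal. Let $t\ge0$ be minimal with $\varpi^th\in\Lambda_\infty$, so that $t=0$ for large $p$. Let $h_1$ be the image of $h$ in $\Lambda[1/p]$.

**Corollary D.** *Under the hypotheses of Theorem C:*

1. *The classes $\varpi^t\mathrm{BF}^{\boldsymbol\alpha}_m$ factor, through the logarithmic matrix, into four integral signed Euler systems.*
2. *(Kato's main conjecture.) On each component where $z_1\ne0$, the module $\mathbf H^2$ is torsion and*
$$\operatorname{char}\big(\textstyle\bigwedge^2H_1/\Lambda\varpi^tz_1\big)=\varpi^th_1\cdot\operatorname{char}\mathbf H^2 .$$
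3. *(Pottharst's main conjecture.) Let $k>k'$. Let $L_p$ and $\widetilde H^2$ be the smoothed $p$-adic $L$-function and the analytic Selmer module attached to $\alpha_1$ (§5). On each component where $L_p\neq0$, the module $\widetilde H^2$ is torsion and*
$$L_p\,\mathcal H=h_1\cdot\operatorname{char}_{\mathcal H}\widetilde H^2 .$$
4. *If $k-k'\geq3$, then $L_p$ and $z_1$ are non-zero on every component. Moreover $H^1_{\rm f}(\mathbf Q,V^*(s))=H^1_{\rm f}(\mathbf Q,V(1-s))=0$ for all integers $s$ with $(k+k')/2<s\le k-1$.*

Part 3 contains the Rankin–Selberg divisibility of [LZ25] in weights at least 2, without the hypotheses on $\tau$ and on local zeros. It also gives a lower bound for the Selmer group. Since $h_1$ is bounded, it has finitely many zeros, so the main conjecture is an *equality* at all but finitely many points of each such component.

Two limitations should be stated. First, we do not determine $h$, which is the remaining half of the main conjecture. Second, [BLLV] formulate integrality with the naive exterior power, whereas we prove it for Rubin's lattice, as in [BS]. The two agree for $m=1$, and for every $m$ after inverting $p$.

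### 1.4 The method

We replace Kolyvagin primes by primes $q$ with *trivial* Frobenius and patch them. Each such prime contributes two variables: $Y_q$ from inertia and $Z_q$ from Frobenius. The Euler system becomes a vector in the kernel of a matrix with one more column than rows, and $b$ becomes the vector of maximal minors of that matrix.

A tangent-space computation shows that, after the substitution $Y_q=t_qZ_q$, the minors vanish only in codimension two. They then generate the kernel. A second use of the same computation shows that the Euler system vanishes to order $d$ along $Y_q=Z_q=0$. This allows us to divide out the factor introduced by the substitution.

Patching Euler systems by ultrafilters is due to Sweeting [Sw] and is the tool of [LZ25]. Trivial primes were used in deformation theory by Hamblen–Ramakrishna [HR]. Auxiliary primes with no Frobenius-fixed vectors appear in [Ru, §9.1].

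## 2. The basic Euler system

We use Selmer complexes [Ne] and follow the construction of [BS]. For $\ell\in\Sigma\setminus p$, let $C^+_\ell=R\Gamma(\mathbf F_\ell,T^{I_\ell}\otimes\Lambda_m)$ be the unramified local condition. Its cone in local cohomology is
$$C_\ell^-=R\Gamma(\mathbf F_\ell,H^1(I_\ell,T)\otimes\Lambda_m)[-1].$$
Define
$$C_m=\operatorname{fibre}\Big(R\Gamma(\mathbf Z[1/\Sigma m],T\otimes\Lambda_m)\to\bigoplus_{\ell\in\Sigma\setminus p}C_\ell^-\Big).$$
This complex is perfect. Since $\sigma_\ell$ has infinite order in $\Gamma$, we have $H^1(C_\ell^-)=0$. Thus $H^1(C_m)=H_m$ and $H^2(C_1)=\mathbf H^2$.

Let $\mathbf k$ be a residue field of $\Lambda_m$. Because of $\sigma$, neither $T\otimes\mathbf k$ nor its Cartier dual has invariants. By Poitou–Tate duality, the global $H^2$ of $T\otimes\mathbf k$ surjects onto the sum of the local ones. Also $C^-_\ell\otimes^L\mathbf k$ has no cohomology in negative degrees, since $T^{I_\ell}$ is saturated.

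Hence $C_m\otimes^L\mathbf k$ has cohomology only in degrees 1 and 2. By Tate's Euler characteristic formula,
$$C_m\simeq[F_m\xrightarrow{\ \mathsf D_m\ }F_m'],$$
with free modules in degrees 1 and 2 whose ranks differ by $r$.

Contract a basis of $\det F_m$ with all the rows of $\mathsf D_m$. This gives $b_m\in\bigwedge^rF_m$, whose coordinates are the maximal minors of $\mathsf D_m$. The ring $\Lambda_m[1/p]$ is a product of principal ideal domains, so $b_m\in\bigwedge^rH_m[1/p]$. Any two presentations differ by isomorphisms and trivial summands, so $b_m$ is well defined up to $\Lambda_m^\times$.

The ring $\Lambda_m$ is Gorenstein and $F_m/H_m$ is torsion-free. So at each height-one prime, functionals on $H_m$ extend to $F_m$. It follows that $b_m$ lies in Rubin's lattice, and that its contraction with $r-1$ functionals $H_m\to\Lambda_m$ lies in $H_m$.

For $\ell\nmid m$ outside $\Sigma$ there is an exact triangle
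$$C_m\to C_{m\ell}\otimes^L\Lambda_m\to\big[T(-1)\otimes\Lambda_m\xrightarrow{1-\operatorname{Fr}_\ell}T(-1)\otimes\Lambda_m\big],\tag{2.1}$$
with the last complex in degrees 1 and 2. Its differential has determinant $P_\ell$, which is a non-zero-divisor. The middle term therefore has a block triangular presentation, and $P_\ell^{-1}\operatorname{cor}$ maps $\Lambda_{m\ell}^\times b_{m\ell}$ to $\Lambda_m^\times b_m$. These sets are compact and non-empty. We fix an element $b$ of their inverse limit.

On a component of $\Lambda$ where $b_1\ne0$, the module $\mathbf H^2$ is torsion. There $H_1$ is reflexive, hence free of rank $r$. Localising at height-one primes gives
$$\operatorname{char}\big(\textstyle\bigwedge^rH_1/\Lambda b_1\big)=\operatorname{char}\mathbf H^2.\tag{2.2}$$

## 3. The Euler system argument

### 3.1 Statement

Let $\mathcal O'$ be the integers of a finite extension of $E$. Let $R$ be a local $\Lambda$-algebra of one of two kinds:

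- $R=\mathcal O'$;
- $R=\mathcal O'[[x]]$, with $\gamma\mapsto1+\rho x$ for some non-zero $\rho\in\mathcal O'$.

An *Euler system over $R$* is a family $c_m\in H^1(\mathbf Z[1/\Sigma m],T\otimes R[\Delta_m])$ satisfying the norm relations. These groups are torsion-free over $R[\Delta_m]$, because $H^0(\mathbf Q,T\otimes M)=0$ for every module $M$.

Write $G_{\mathbf Q_p}^{\rm ab}=\Gamma\times U$, where $U$ is the unramified Galois group, generated by $\sigma_p$. A *local functional* is a natural transformation
$$\lambda_M:H^1(\mathbf Q_p,T\otimes M)\to M^{r-1}$$
on finite $R[[U]]$-modules $M$. It extends to compact modules by passing to limits.

Let $S$ be a complete noetherian local $R[[U]]$-algebra with finite residue field. Compute the cohomology of $T\otimes S$ at $p$ by a finite free complex $[L^0\to L^1\to L^2]$. The functor of 1-cocycles is represented by a quotient of $(L^1)^*$. By Yoneda's lemma, $\lambda$ is induced by a map of complexes $L^\bullet\to S^{r-1}[-1]$.

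Thus $\lambda$ gives $r-1$ extra rows for $\mathsf D_m$. Contracting $b_m$ with them gives an Euler system $\lambda(b)$ over $R$, which is killed by $\lambda$.

Each local factor $A$ of $R[[U]]$ is a one-variable power series ring over an unramified extension of $R$. Let $J_A\subset A$ be the ideal generated by the determinants of $(r-1)$-tuples in the image of $\lambda_A$. For $r=1$ we have $J_A=A$.

**Theorem 3.1.** *Let $0\ne a\in R$.*

*(i) Suppose $a\in J_AA_{\mathfrak q}$ for every $A$ and every height-one prime $\mathfrak q\ni p$ of $A$. If $h\in R[[\Delta]][1/p]$ and $h\lambda(b)$ is an Euler system over $R$, then $ah\in R[[\Delta]]$. In particular, $h\lambda(b)=0$ implies $h=0$.*

*(ii) Suppose $R=\mathcal O'[[x]]$, and $a\in J_AA_{\mathfrak q}$ for every $A$ and every height-one prime $\mathfrak q$. Then every Euler system $c$ over $R$ killed by $\lambda$ satisfies $ac=h\lambda(b)$ for a unique $h\in R[[\Delta]]$.*

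Theorem A follows from (ii) and (2.2), on taking $r=1$ and $\rho=a=1$.

In the rest of §3, $c$ is an Euler system over $R$ killed by $\lambda$. In case (i) it is $h\lambda(b)$. We fix $m$ and a local factor $R'$ of $R[\Delta_m]$.

### 3.2 Patching

Fix a non-principal ultrafilter on the positive integers. Limits and the words "almost all" refer to it.

An *ultraprime* is a sequence $q=(q_n)$ of primes outside $\Sigma$ with $q_n\equiv1\pmod{mp^n}$. We identify sequences that agree for almost all $n$. For each $q_n$, fix a decomposition group, a generator $\iota_q$ of tame inertia, and a Frobenius element $\operatorname{Fr}_q$ fixing $\mu_{q_n}$. Then $\iota_q$ identifies $\Delta_{q_n}/p^n$ with $\mathbf Z/p^n$.

For a finite set $P$ of ultraprimes, put $m_n=m\prod_{q\in P}q_n$ and $S=R'[[\mathbf Z_p^P]]$. Let $\mathfrak m$ be the maximal ideal of $S$. For a suitable sequence $j(n)\to\infty$, the ring $S/\mathfrak m^{j(n)}$ is a quotient of $R[\Delta_{m_n}]$.

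By (2.1), the minimal free complexes representing $C_{m_n}\otimes^LS/\mathfrak m^{j(n)}$ have bounded ranks. As $S$ is compact, their matrices have a limit, which is a complex $[F\to F']$ of finite free $S$-modules. Its cohomology with coefficients in a finitely generated module $M$ is
$$\varprojlim_j\ \operatorname{ult}_n\,H^i(C_{m_n}\otimes^LM/\mathfrak m^jM),$$
where ult denotes the ultraproduct. This is independent of the choices. By (2.1), enlarging $P$ induces an injection on $H^1$ for every $M$.

The same construction applies to the local and global Galois cohomology complexes of $T$ and $T^*(1)$, to maps between these complexes, and to cocycles. Exact sequences and duality pass to the limit, because for each $j$ the groups involved are finite of bounded order. From now on, cohomology means patched cohomology.

Call $q$ *auxiliary* if $\operatorname{Fr}_q$ acts on $T/\varpi$ as $-1$. Then the local cohomology at $q$ vanishes. The Euler factor at $q$ is congruent to $2^d$ modulo $\mathfrak m$, so it is a unit.

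### 3.3 The base ring

Consider the primes $\ell$ that lie in $\Sigma$ or divide $m$. Their Kummer characters $G_{\mathbf Q(\mu_{mp^\infty})}\to\mathbf Z_p(1)$ are non-zero, so their kernels have measure zero. Some element therefore acts on $T/\varpi$ as $-1$ and lies in none of these kernels. Approximate it by Frobenius elements. This gives an auxiliary ultraprime $q_0$ such that each of these primes $\ell$ has non-zero image in the corresponding group $\mathbf Z_p$.

Put $B=R'[[\mathbf Z_p^{\{q_0\}}]]=R'[[W]]$. This ring is reduced and Cohen–Macaulay, and it has a unique prime $\mathfrak p_0$ minimal over $p$. Since $p$ has non-zero image in the $W$-direction, $B$ is finite over a local factor $A$ of $R[[U]]$. It is flat over $A$, because $A$ is regular of the same dimension.

Call a prime $\mathfrak p$ of $B$ *relevant* if it is minimal, or equals $\mathfrak p_0$, or, in case (ii), has height one. Write $K$ for its residue field and $T_K=T\otimes K$.

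**Lemma 3.2.** *Let $\mathfrak p$ be relevant.*

*(a) One of $\gamma,\sigma_p$ has image in $K$ transcendental over the image of $\mathcal O$. Hence $H^0(\mathbf Q_p,T_K)=H^2(\mathbf Q_p,T_K)=0$.*

*(b) The map from $H^1$ of the Selmer complex to Galois cohomology is injective with coefficients in $K$. It is bijective with coefficients in $S$ whenever $q_0\in P$.*

*(c) Let $\ell\mid m$. Then $H^2(\mathbf Q_\ell,T_K)=0$, except possibly when $\mathfrak p$ has height one, $p\notin\mathfrak p$, and $\Delta_\ell$ has trivial image in $K^\times$.*

*Proof.* If $\mathfrak p$ is minimal or equals $\mathfrak p_0$, then $W$ is transcendental. So is $\sigma_\ell$, for each $\ell$ in $\Sigma$ or dividing $m$.

(a) Only the case $p\notin\mathfrak p$ of height one remains. If both elements were algebraic, $\mathfrak p$ would contain a non-zero power series in $x$ alone and another in $W$ alone. It would then have height at least two. The vanishing follows because the eigenvalues of Galois elements on $T$ and $T(-1)$ are algebraic.

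(b) If $K$ has characteristic zero, $C_\ell^-\otimes^LK$ lives in degrees 1 and 2. Otherwise it is acyclic, since $\sigma_\ell$ is transcendental. This gives the injectivity.

For the second claim, note that a polynomial in $\sigma_\ell^{-1}$ over $\mathcal O$ with constant term 1 is a non-zero-divisor in both $S/\varpi$ and $S$. Filter $H^1(I_\ell,T)$ by Frobenius-stable submodules whose quotients are free or killed by $\varpi$. We find that $\operatorname{Fr}_\ell-1$ is injective on $H^1(I_\ell,T)\otimes S$. So $C_\ell^-\otimes^LS$ has cohomology only in degree 2.

(c) The group is the space of coinvariants of $T_K(-1)$. It vanishes if $\Delta_\ell$ acts non-trivially or if $\sigma_\ell$ is transcendental. ∎

Call a relevant prime *good* if $H^2(\mathbf Q_\ell,T_K)=0$ for all $\ell\mid m$ and $\lambda:H^1(\mathbf Q_p,T_K)\to K^{r-1}$ is onto. Minimal primes are good, because $J_A\ne0$.

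### 3.4 Trivial primes

Call $q$ *trivial* if $\operatorname{Fr}_{q_n}$ acts trivially on $T/p^n$ and $q_n\equiv1\pmod{q_{0,n}}$.

A *level* is a finite set $Q=Q^t\sqcup Q^a$ of trivial and auxiliary ultraprimes, not containing $q_0$, with the following property: the elements $\operatorname{Fr}_q$, for $q\in Q^t$, have linearly independent images in $\mathbf F_p^{Q^a}$. Removing trivial primes from a level leaves a level.

Every finite set of trivial and auxiliary ultraprimes other than $q_0$ is contained in a level. Indeed, by ramification, the radicals $q_n^{1/p}$ for $q\in Q^t$ generate independent extensions of $\mathbf Q(T/\varpi,\mu_{mp^n})$. Chebotarev's theorem then gives, for each $q\in Q^t$, an auxiliary ultraprime modulo which $q$ is the only member of $Q^t$ that is not a $p$-th power.

Apply §3.2 with $P=Q\cup\{q_0\}$, and write $S=S_Q$. For $q\in Q^t$, let $\iota_q$ and $\operatorname{Fr}_q$ act on $S$ as $1+Y_q$ and $1+Z_q$. By the definition of a level,
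$$S=B[[(Y_q,Z_q)_{q\in Q^t},Z']]$$
for some further variables $Z'$. Setting $Y_q=0$ removes $q$ from the level, and the Euler factor at $q$ is $(-Z_q)^d$.

In the limit, $\operatorname{Fr}_q$ and $\iota_q$ commute. So the local cohomology at $q$ is computed by the Koszul complex
$$T_S\xrightarrow{(Z_q,\,Y_q)}T_S^{\,2}\xrightarrow{(u,s)\mapsto Y_qu-Z_qs}T_S,\qquad T_S=T\otimes S.\tag{3.1}$$
Here $u$ and $s$ are the values of a cocycle at $\operatorname{Fr}_q$ and $\iota_q$.

Localisation is a map of complexes from $[F\to F']$ to (3.1). Write $(u_q,s_q):F\to T_S^2$ for its degree-one part. In degree two, the map $F'\to\bigoplus_{q\in Q^t}T_S$ is onto, by Nakayama's lemma and the surjectivity of $H^2$ noted in §2. Split this surjection, and append the rows $\lambda$ to the differential. We obtain a matrix
$$\mathsf M=\big(\mathsf M_0;\ (Y_qu_q-Z_qs_q)_{q\in Q^t}\big)\tag{3.2}$$
with one more column than rows. Each $q$ contributes $d$ rows, and $\mathsf M_0$ consists of all the other rows.

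By Lemma 3.2(b), the classes $c_{m_n}$ patch to a vector $c_Q\in\ker\mathsf M\subset F$. The classes $\lambda(b_{m_n})$ patch to a vector $b_Q$, which is a unit times the vector of signed maximal minors of $\mathsf M$. Both families satisfy the norm relations as $Q$ varies.

Fix a good prime $\mathfrak p$. For a finite set $I$ of trivial ultraprimes, let $\mathcal X_I$ and $\mathcal X'_I$ be the global $H^1$ of $T_K$ and of $T_K^*(1)$, with ramification allowed at $\Sigma$, $m$, $q_0$ and $I$. These are finite-dimensional over $K$. Allowing ramification at more auxiliary primes does not change them. Below we evaluate $\mathsf M_0,u_q,s_q$ in $K$ through the augmentation $S\to B$.

**Lemma 3.3.** *The space of linear relations*
$$\xi_0\mathsf M_0+\sum_{q\in Q^t}(\xi_qu_q+\xi'_qs_q)=0\qquad(\xi_q,\xi_q'\in T_K^*)$$
*embeds in $\mathcal X'_{Q^t}$. The class $y$ attached to a relation satisfies $y(\iota_q)=\xi_q$ and $y(\operatorname{Fr}_q)=-\xi'_q$, up to a unit depending only on $q$.*

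*Proof.* Over $B$, the differentials of (3.1) vanish. Hence the two-term complex with matrix $(\mathsf M_0;(u_q,s_q)_q)$ is a Selmer complex $\widetilde C$. Its local conditions $C_v^+$ are:

- unramified at $\Sigma\setminus p$;
- the fibre of $\lambda$ at $p$;
- relaxed at the primes dividing $m$ and at auxiliary primes;
- the module $T\otimes B$ in degree 0 at each $q\in Q^t$.

There is an exact sequence
$$H^2_c(T_K)\to H^2(\widetilde C\otimes K)\to\bigoplus_vH^2(C_v^+\otimes K),$$
where $H_c^2$ is compactly supported cohomology. The last term vanishes because $\mathfrak p$ is good. The space of relations is dual to the middle term, so it embeds in $H^2_c(T_K)^*$.

Since $H^3_c$ vanishes, Poitou–Tate duality gives
$$\operatorname{Hom}_B(H^2_c(T\otimes B),M)=H^1\big(\operatorname{Hom}_B(T\otimes B,M)(1)\big)$$
for finite $M$. By passing to limits it holds for $M=B/\mathfrak p$. Hence $H^2_c(T_K)^*=\mathcal X'_{Q^t}$.

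The boundary map $H^1(\mathbf Q_q,T_K)\to H^2_c(T_K)$ is dual to localisation. Its composite with the map to $H^2(\widetilde C\otimes K)$ is, up to sign, induced by the inclusion of the summand $T_K^2$. The local Tate pairing is, up to a unit,
$$\langle u,y(\iota_q)\rangle-\langle s,y(\operatorname{Fr}_q)\rangle.$$
The formulas follow. ∎

### 3.5 Transversality

A trivial ultraprime $q\notin I$ defines a bilinear form on $\mathcal X_I\times\mathcal X'_I$ by
$$\beta_q(x,y)=\langle x(\operatorname{Fr}_q),y(\operatorname{Fr}_q)\rangle .$$
Say that $Q$ *controls* a subset $I\subset Q^t$ at $\mathfrak p$ if the forms $\beta_q$, for $q\in Q^t\setminus I$, span the space of all bilinear forms. This property persists when $Q$ is enlarged.

**Lemma 3.4.** *Every level containing $I$ is contained in a level that controls $I$ at $\mathfrak p$.*

*Proof.* Let $\Omega$ be the field cut out by $T\otimes\Lambda_\infty$, $\Gamma$ and $\Delta$ together. The element $\sigma$ is central in $\operatorname{Gal}(\Omega/\mathbf Q)$ and acts as $-1$ on all our coefficient modules. So restriction of $H^1$ to $G_\Omega$ is injective.

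Let $\mathbf G=\prod_nG_{\mathbf Q}$, acting on $T_K$ and $T_K^*(1)$ through limits. Let $\mathbf G_0=\prod_nG_\Omega$. Evaluating cocycles gives a $\mathbf G$-equivariant homomorphism
$$(e,e'):\mathbf G_0\to\operatorname{Hom}(\mathcal X_I,T_K)\oplus\operatorname{Hom}(\mathcal X_I',T_K^*(1)).$$
By the injectivity of restriction, no non-zero class is killed by all of $\mathbf G_0$. Since $T_K$ is absolutely irreducible, the image of $e$ spans the first summand over $K$. Likewise the image of $e'$ spans the second.

By Lemma 3.2(a), $T_K$ and $T_K^*(1)$ have different determinants, so they are not isomorphic. Hence the image of $(e,e')$ spans the whole direct sum.

Let $\mathcal B$ be the span of the forms $\langle e(g)x,e'(g)y\rangle$, for $g\in\mathbf G_0$. By polarisation, $\mathcal B$ contains
$$\langle e(g_1)x,e'(g_2)y\rangle+\langle e(g_2)x,e'(g_1)y\rangle .$$
This expression is $K$-bilinear in $(e,e')(g_1)$ and $(e,e')(g_2)$. We may therefore substitute arbitrary elements $(\phi,0)$ and $(0,\phi')$ of the direct sum. So $\mathcal B$ contains every form $\langle\phi x,\phi'y\rangle$, and hence every bilinear form.

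Given $g=(g_n)\in\mathbf G_0$, Chebotarev's theorem provides new primes $q_n$ whose Frobenius agrees with $g_n$ on any prescribed finite Galois extension. Take this extension to contain $\mu_{mq_{0,n}p^n}$ and the splitting field of $T/p^n$. Take it also to split the $n$-th terms, modulo $\mathfrak m^j$ for $j\le n$, of integral bases of $\mathcal X_I$ and $\mathcal X_I'$. Then $q$ is trivial, and $\beta_q$ is the form attached to $g$.

Add finitely many such $q$ whose forms span $\mathcal B$, and complete the resulting set to a level. ∎

Let $\overline{\mathsf M}(Y,Z)$ be the matrix (3.2) with $\mathsf M_0,u_q,s_q$ evaluated in $K$ and with $Y_q,Z_q$ kept as variables. Its maximal minors are homogeneous of degree $d$ in each pair $(Y_q,Z_q)$. Let $\mathcal Z\subset(\mathbf P^1_K)^{Q^t}$ be their common zero locus.

**Lemma 3.5.** *Suppose $Q$ controls $I$ at the good prime $\mathfrak p$. Then $\mathcal Z$ has codimension at least two at each of its geometric points that satisfies $Y_q=0$ for all $q\notin I$.*

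*Proof.* Near such a point, set $Z_q=1$ and $t_q=Y_q$ for $q\notin I$. Let the matrix have corank $i\ge1$ at the point, so that its kernel has dimension $i+1$.

A vector $x$ in the kernel has $s_qx=0$ for $q\notin I$. By Lemma 3.2(b), the kernel embeds in $\mathcal X_I\otimes\overline K$.

An element of the dual of the cokernel is a relation
$$\xi_0\mathsf M_0+\sum_q\zeta_q(Y_qu_q-Z_qs_q)=0.$$
By Lemma 3.3, such relations correspond injectively to classes $y$. For $q\notin I$ we have $y(\iota_q)=0$ and, up to a unit, $y(\operatorname{Fr}_q)=\zeta_q$. So the dual of the cokernel embeds in $\mathcal X'_I\otimes\overline K$.

Near the point, row and column operations reduce the matrix to an identity block and an $i\times(i+1)$ block $\mathsf N$ which vanishes at the point. The derivative $\partial\mathsf N/\partial t_q$ there is the map from kernel to cokernel induced by $\partial\overline{\mathsf M}/\partial t_q$. As a bilinear form it is $\zeta_q(u_qx)$, which is a unit times $\beta_q(x,y)$.

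By hypothesis these forms span. So $\mathsf N$ defines a map to the space of $i\times(i+1)$ matrices which is smooth at the point. In that space, the matrices of rank less than $i$ have codimension two. ∎

### 3.6 Order of vanishing

The norm relation only shows that $c_Q\in(Y_q,Z_q^d)F$. The next result is what allows us to use trivial primes.

**Proposition 3.6.** *For every level $Q$ and every $q\in Q^t$, we have $c_Q\in(Y_q,Z_q)^dF$.*

*Proof.* The claim says that a class with coefficients in $S/(Y_q,Z_q)^d$ vanishes. It suffices to prove it for a larger level. To descend, first set $Y_{q'}=0$ for the new trivial primes $q'$, and cancel their Euler factors $(-Z_{q'})^d$. These are non-zero-divisors modulo $(Y_q,Z_q)^d$. Then remove the new auxiliary primes, whose Euler factors are units.

So assume that $Q$ controls $\{q\}$ at every minimal prime of $B$. Since $B$ is reduced, we may work in $K[[Y,Z,Z']]$ for one minimal prime at a time. This ring is factorial.

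By (3.2), every maximal minor of $\mathsf M$ lies in $\prod_{q'\in Q^t}(Y_{q'},Z_{q'})^d$. Its homogeneous part of degree $d|Q^t|$ is the corresponding minor of $\overline{\mathsf M}$. By Lemma 3.5, these parts are not all zero.

Let $\Psi$ be the greatest common divisor of the coordinates of $b_Q$, and let $\Psi_0$ be its lowest-degree homogeneous part. Then $\Psi_0$ divides every minor of $\overline{\mathsf M}$. So it is homogeneous in each pair $(Y_{q'},Z_{q'})$, and its zero locus is contained in $\mathcal Z$.

Suppose $\Psi_0$ had positive degree in $(Y_q,Z_q)$. Its zero locus would then be a divisor meeting the projective line on which $Y_{q'}=0$ for all $q'\ne q$. This contradicts Lemma 3.5. Therefore $\Psi_0$ does not involve $Y_q$ or $Z_q$, and so $\Psi\notin(Y_q,Z_q)$.

The ideal $(Y_q,Z_q)^d$ is primary, so it contains the coordinates of $b_Q/\Psi$. The kernel of $\mathsf M$ has rank one, and is generated by the primitive vector $b_Q/\Psi$. It contains $c_Q$, which proves the claim. ∎

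### 3.7 Proof of Theorem 3.1

**Step 1: divisibility at good primes.** Map $S$ to $S'=B[[(t_q,Z_q)_{q\in Q^t},Z']]$ by $Y_q=t_qZ_q$. By Proposition 3.6, the vectors
$$c'_Q=c_Q\Big/\prod_q(-Z_q)^d,\qquad b'_Q=b_Q\Big/\prod_q(-Z_q)^d$$
lie in $F\otimes S'$. Both are killed by
$$\mathsf M'=\big(\mathsf M_0;(t_qu_q-s_q)_q\big),$$
and $b'_Q$ is a unit times the vector of signed maximal minors of $\mathsf M'$.

Let $\mathfrak p$ be good, and let $Q$ control $\emptyset$ at $\mathfrak p$. Put $\mathfrak P=(\mathfrak p,t,Z,Z')\subset S'$. Modulo $(\mathfrak p,Z,Z')$, the matrix $\mathsf M'$ becomes $\overline{\mathsf M}(t,1)$. By Lemma 3.5, its minors generate an ideal of height at least two in $K[[t]]$; here the unit ideal is allowed.

The ring $K[[t]]$ is the completion of the closed fibre of $S'_{\mathfrak P}$ over $B[[Z,Z']]_{(\mathfrak p,Z,Z')}$. By the fibre dimension inequality, the minors of $\mathsf M'$ generate an ideal of height at least two in $S'_{\mathfrak P}$. This ring is Cohen–Macaulay, so the ideal has grade at least two.

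The Buchsbaum–Eisenbud criterion [Ei, Theorem 20.9] now shows that the kernel of $\mathsf M'$ over $S'_{\mathfrak P}$ is free on $b'_Q$. Hence
$$c'_Q=h'b'_Q\qquad\text{for a unique }h'\in S'_{\mathfrak P}.$$
Let $h_{\mathfrak p}\in B_{\mathfrak p}$ be the augmentation of $h'$.

**Step 2: independence of the level.** Let $Q\subset\widetilde Q$. First set $t_q=0$ for the new trivial primes, and then remove the new auxiliary primes. By the norm relations, this sends $c'_{\widetilde Q}$ and $b'_{\widetilde Q}$ to the same unit multiple of $c'_Q$ and $b'_Q$. Any two levels lie in a common one, so $h_{\mathfrak p}$ is independent of $Q$.

The elements $h_{\mathfrak p}$, for minimal $\mathfrak p$, define an element $h_B$ of the total fraction ring of $B$. One level can control $\emptyset$ at finitely many primes at once. Hence $h_B\in B_{\mathfrak p}$ for every good $\mathfrak p$. Removing all the primes of $Q$ in the same way gives
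$$c_\emptyset=h_B\,b_\emptyset .\tag{3.3}$$

**Step 3: $ah_B\in B_{\mathfrak p}$ for every relevant $\mathfrak p$ of height one.** We reduce to the case of a good prime.

Suppose that $p\notin\mathfrak p$ and that $\Delta_\ell$ is trivial in $K^\times$ for some $\ell\mid m$. Then $B_{\mathfrak p}$ is a localisation of $B/(\Delta_\ell-1)$. This quotient is a base ring for $m/\ell$, with the same $q_0$. Over it, $c'_Q$ and $b'_Q$ are $P_\ell$ times their counterparts for $m/\ell$, and $P_\ell$ is a unit at the minimal primes. So $h_B$ restricts to its counterpart for $m/\ell$. By induction on $m$ and Lemma 3.2(c), we may assume that $H^2(\mathbf Q_\ell,T_K)=0$ for all $\ell\mid m$.

The prime $\mathfrak q=\mathfrak p\cap A$ has height one. By Lemma 3.2(a), the local complex at $p$ over the discrete valuation ring $A_{\mathfrak q}$ is a free module in degree one. After clearing denominators, we can therefore write
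$$\epsilon\lambda=G\lambda_0.$$
Here $\epsilon\in A\setminus\mathfrak q$, and $\lambda_0$ is a local functional on $A$-modules which is onto at $\mathfrak q$. The factor $G$ is a square matrix over $A$ whose determinant generates $J_AA_{\mathfrak q}$.

Since $\det G$ is a non-zero-divisor in each $S_Q$, the functional $\lambda_0$ kills each $c_Q$. So §§3.4–3.6 and Steps 1–2 apply to $\lambda_0$, for which $\mathfrak p$ is good. We have $\epsilon^{r-1}\lambda(b)=\det G\cdot\lambda_0(b)$. It follows that $\det G\cdot h_B\in B_{\mathfrak p}$. By hypothesis, $\det G$ divides $a$ in $A_{\mathfrak q}$. This completes Step 3.

**Step 4: conclusion.** In case (i), $h_B$ is the limit of the images of $h$, so it lies in $B[1/p]$. Thus
$$ah_B\in B[1/p]\cap B_{\mathfrak p_0}=B.$$
Setting $W=0$ shows that $ah$ has integral image in $R'[1/p]$. This holds for all $m$ and $R'$, so $ah\in R[[\Delta]]$. If $h\lambda(b)=0$, apply this to $p^{-j}h$ for every $j$ to get $h=0$.

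In case (ii), $ah_B$ is regular at every height-one prime. So it lies in the Cohen–Macaulay ring $B$. Multiply (3.3) by $a$, set $W=0$, and cancel the unit Euler factor at $q_0$. We get $ac_m\in R'\lambda(b_m)$ on the factor $R'$.

The sets $\{h_m\in R[\Delta_m]:ac_m=h_m\lambda(b_m)\}$ are therefore non-empty and compact. They form an inverse system, because each $P_\ell$ is a non-zero-divisor in $R[\Delta_m]$. Any element $h$ of the limit satisfies $ac=h\lambda(b)$. It is unique by (i). ∎

## 4. From unbounded rank one to bounded rank two

We keep the hypotheses of Theorem B.

### 4.1 The regulator

Let $D$ be the $(\varphi,\Gamma)$-module of $T$, and let $N\subset D$ be its Wach module over $\mathcal O[[\pi]]$. Let $\mathcal R^+$ be the ring of analytic functions on $|\pi|<1$, and put $\Phi=\varphi(\pi)/\pi$. We use the following facts.

- We have $\Phi^w\varphi^*N\subset N\subset\varphi^*N$, and $\Gamma$ acts trivially on $N/\pi N$. There is an inclusion $N\subset\mathcal R^+\otimes D_{\rm cris}(V)$ which identifies $N/\pi N$ with a lattice in $D_{\rm cris}(V)$ [Be04].
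- The image of $\{y\in N:\varphi y\in N\}$ in $D_{\rm cris}(V)$ is a lattice $\operatorname{Fil}^0_T$ in $\operatorname{Fil}^0$ [Be04, Théorème III.4.4].
- For $L/\mathbf Q_p$ finite unramified, $H^1_{\rm Iw}(L,T)=(N\otimes\mathcal O_L)^{\psi=1}$ [Be03, Theorem A.3]. This uses the hypothesis on roots of unity.
- The module $(\varphi^*N)^{\psi=0}$ is free of rank $d$ over $\Lambda$ [LLZ10, §3].

Scale $\eta$ so that $\eta(\operatorname{Fil}^0_T)=\mathcal O$. Choose $\tilde e\in N$ with $\varphi\tilde e\in N$ whose image $e_0\in\operatorname{Fil}^0_T$ satisfies $\eta(e_0)=1$.

Fix trace-compatible normal bases $\nu_L$ of the rings $\mathcal O_L$. The map $1-\varphi$, followed by the inverse of the Mellin transform $\mathcal H\cong(\mathcal R^+)^{\psi=0}$, is Perrin-Riou's regulator $\mathcal L$. A basis of $(\varphi^*N)^{\psi=0}$ gives Coleman maps $\operatorname{Col}_j:H^1(\mathbf Q_p,T\otimes\Lambda[[U]])\to\Lambda[[U]]$ and a factorisation
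$$\mathcal L=\sum_{j=1}^d\operatorname{Col}_j\cdot\,\mathbf m_j,\qquad\mathbf m_j\in\mathcal H\otimes D_{\rm cris}(V).\tag{4.1}$$
The $\mathbf m_j$ form the *logarithmic matrix*.

The same formulas over each $L$, summed over the places above $p$, define $\operatorname{Col}_j:H_m\to\Lambda_m$ and $\mathcal L_\eta=\eta\circ\mathcal L$ on $H_m$. The normal bases used in [BLLV] change these maps by a unit of $\mathbf Z_p[[\Delta]]$.

We also need the interpolation formula [LZ14, Appendix B]. Let $j\ge0$, and let $\theta,\xi$ be finite-order characters of $\Gamma,U$. Up to a non-zero scalar independent of $y$,
$$\mathcal L(y)(\chi^j\theta\xi)=\mathcal E\cdot\exp^*(y_{\chi^j\theta\xi}),\qquad \exp^*(y_{\chi^j\theta\xi})\in\operatorname{Fil}^{-j}.\tag{4.2}$$
If $\theta$ has conductor $p^n>1$, then $\mathcal E=\varphi^n$. If $\theta=1$, then
$$\mathcal E=(1-p^j\xi(\sigma_p)\varphi)\,(1-p^{-1-j}\xi(\sigma_p)^{-1}\varphi^{-1})^{-1},$$
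provided this is defined.

Put $\delta=\gamma-\chi(\gamma)^{-1}$.

**Lemma 4.1.** *Each $\delta\operatorname{Col}_j$ is induced by a natural transformation $H^1(\mathbf Q_p,T\otimes M)\to M$ on finite $\Lambda[[U]]$-modules.*

*Proof.* The normal bases identify the $(\varphi,\Gamma)$-module of $T\otimes M$ with $D\otimes M$, with Frobenius $\varphi\otimes\sigma_p$. Let $\gamma_0$ generate $\Gamma$. By Herr's theorem, Galois cohomology is the Koszul cohomology of $(\psi-1,\gamma_0-1)$ on this module [CC].

The submodule $N'=\pi^{-1}N$ is stable under $\psi$. Modulo $\varpi$ we have $\psi(\pi^{-i}N)\subset\pi^{-\lceil i/p\rceil}N$. So $\psi$ is locally nilpotent on $(D/N')\otimes M$, and we may replace $D$ by $N'$.

The operator $1-\varphi\psi$ maps $N'$ into $(\varphi(\pi)^{-1}\varphi^*N)^{\psi=0}$, and $\delta$ maps the latter into $(\varphi^*N)^{\psi=0}$. A cocycle is a pair $(y',y)$ with $(\psi-1)y=(\gamma_0-1)y'$. Send it to
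$$\delta(1-\varphi\psi)y\ \in\ \big((\varphi^*N)^{\psi=0}\otimes M\big)/(\gamma_0-1)=M^d .$$
This map kills coboundaries and is natural in $M$. Fontaine's isomorphism represents the class of a $\psi$-invariant element $y$ by $(0,y\otimes1)$, up to a fixed normalising unit. On such classes the map is therefore $\delta(1-\varphi)$. ∎

For $n\ge2$ put $\gamma_n=\gamma^{p^{n-2}}$ and
$$\Pi_n=\big(\gamma-\chi(\gamma)^w\big)\prod_{j=0}^{w-1}\big(\gamma_n-\chi(\gamma_n)^j\big)\in\Lambda .$$
If $\theta$ has conductor $p^n$, then $\theta(\gamma_n)$ is a primitive $p$-th root of unity. Hence
$$\operatorname{ord}\Pi_n(\theta)=\frac w{p-1}+\frac1{p^{n-2}(p-1)} .\tag{4.3}$$

**Lemma 4.2.** *Consider $\mathcal L_\eta$ on $H^1(\mathbf Q_p,T\otimes\Lambda[[U]])$.*

*(a) For each $n\geq2$, its image contains an element $G_n\in\mathcal H$ such that $G_n(\theta)=\alpha^{-n}\Pi_n(\theta)$ for every $\theta$ of conductor $p^n$.*

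*(b) Let $\kappa$ be any character of $\Gamma$. For all but finitely many finite-order characters $\xi$ of $U$, some element of the image is non-zero at $\kappa\xi$.*

*Proof.* (a) Put $y_n=(1+\pi)\varphi^n(\tilde e)$. It is killed by $\psi$. Because $\varphi\tilde e\in N$, it lies in $N_n=\mathcal O[[\pi]]\varphi^{n-1}(N)$.

Filter $N_n$ by the powers of $\varphi^{n-1}(\pi)$. The element $\gamma_n$ acts on the $j$-th graded piece by $\chi(\gamma_n)^j$. So the product over $j$ in $\Pi_n$ maps $N_n$ into $\varphi^{n-1}(\pi)^wN_n$. This is contained in $\pi^wN$, since $\pi^wN$ is stable under $\varphi$. The remaining factor of $\Pi_n$ maps $\pi^wN$ into $\pi^{w+1}N$.

We have $\varphi(\pi^{w+1}N)\subset\Phi\pi^{w+1}N$, so the series
$$\sum_{i\ge0}\varphi^i(\Pi_ny_n\otimes\nu_L)$$
converges. Its sum is $\psi$-invariant and trace-compatible in $L$, and $1-\varphi$ maps it to $\Pi_ny_n\otimes\nu_L$.

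Now $\eta(y_n)=\alpha^{-n}(1+\pi)\varphi^n(\eta\tilde e)$. The function $\eta\tilde e\in\mathcal R^+$ is the Amice transform of a distribution on $\mathbf Z_p$ of total mass 1. Let $\mu_n$ be the push-forward of this distribution under $z\mapsto1+p^nz$. Then the image of $\mathcal L_\eta$ contains
$$G_n=\alpha^{-n}\Pi_n\mu_n.$$
Finally $\mu_n(\theta)=1$, since $\theta$ is trivial on $1+p^n\mathbf Z_p$.

(b) We have $\mu_n(\kappa)\to1$. So $G_n(\kappa)\ne0$ for large $n$, unless $\kappa=\chi^j\theta$ with $0\le j\le w$ and $\theta$ of finite order.

In that case, the following hold for all but finitely many $\xi$:

- The local $H^2$ of $V(\kappa^{-1}\xi^{-1})$ vanishes, so its local $H^1$ is spanned by specialisations of Iwasawa classes.
- No crystalline eigenvalue of this twist is $1$ or $p^{-1}$, so $\exp^*$ maps onto $\operatorname{Fil}^{-j}\supset\operatorname{Fil}^0$.
- The operator $\mathcal E$ is defined and invertible.

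Since $\eta$ is an eigenvector for $\varphi$ and is non-zero on $\operatorname{Fil}^0$, the claim follows from (4.2). ∎

### 4.2 Proof of Theorem B

Fix a character of $\Gamma_{\rm tors}$ and put $X=\gamma-1$. For $n\geq 2$, let $\mathcal O_n$ be the integers of $E(\mu_{p^{n-1}})$, and put
$$\rho_n=\zeta_{p^{n-1}}-1,\qquad R_n=\mathcal O_n[[X/\rho_n]].$$
There is a natural map $\mathcal H\to R_n[1/p]$. The growth hypothesis in Theorem B means:

> **(G)** There is an integer $C$ such that $p^C\alpha^nc$ is an Euler system over $R_n$, for every $n$ and every character of $\Gamma_{\rm tors}$.

**Solving on a disc.** Fix $n$, and choose $i$ such that $p^i\eta(\mathbf m_j)\in R_n$ for all $j$. By Lemma 4.1, $\lambda=p^i\delta\mathcal L_\eta$ is a local functional over $R_n$. Let $a_n\in\mathcal O_n[1/p]$ have absolute value equal to the Gauss norm of $G_n$ on $|X|\le|\rho_n|$.

We claim that $a=p^i\delta a_n$ satisfies the hypothesis of Theorem 3.1(ii). At the prime above $p$, the element $G_n/a_n$ is a unit, and $p^i\delta G_n\in J_A$.

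Next let $\mathfrak q\not\ni p$ have height one, and suppose that $\mathfrak q[1/p]$ contains the image of $\mathcal L_\eta$. It then contains the non-zero element $G_n$, which depends on $X$ alone. So $\mathfrak q$ is generated by a polynomial in $X$. A root of this polynomial gives a character $\kappa$ contradicting Lemma 4.2(b). Hence $\delta\in J_AA_{\mathfrak q}$, and the claim holds.

Apply Theorem 3.1(ii) to $p^C\alpha^nc$, and cancel $p^i\delta$. We obtain
$$c=h^{(n)}\mathcal L_\eta(b),\qquad h^{(n)}\in(p^C\alpha^na_n)^{-1}R_n[[\Delta]].$$

**Boundedness.** The characters $\theta$ of conductor $p^n$ lie in the closed disc $|X|\le|\rho_n|$. So Lemma 4.2(a) and (4.3) give
$$|\alpha^na_n|\ge|\Pi_n(\theta)|\ge p^{-w-1}.$$
Therefore $h^{(n)}\in p^{-C-w-1}R_n[[\Delta]]$, and this bound is independent of $n$.

By the uniqueness in Theorem 3.1, the $h^{(n)}$ are all the same power series in $X$, and its coefficients are defined over $E$. Since $|\rho_n|\to1$, the coefficients are bounded by $p^{C+w+1}$. This gives $h\in\Lambda_\infty[1/p]$. The identity $c=\mathcal L_\eta(hb)$ holds over $\mathcal H$, because $H_m[1/p]$ is projective over $\Lambda[1/p]$.

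**The denominator.** Let $\theta$ have conductor $p^n$, and take $R=\mathcal O_n$ with $\Gamma$ acting through $\theta$. For large $i$, Lemma 4.2(a) shows that Theorem 3.1(i) applies with
$$\lambda=p^i\delta(\theta)\mathcal L_\eta(\cdot)(\theta),\qquad a=p^i\delta(\theta)G_n(\theta).\tag{4.4}$$
If $\alpha^nc(\theta)$ is integral, we conclude that $\Pi_n(\theta)h(\theta)$ is integral.

Let $\phi\in\mathcal O[[X]][1/p]$ be a coefficient of the image of $h$ in $\mathcal O[[X]][\Delta_m][1/p]$. By Weierstrass preparation, $\operatorname{ord}\phi(\theta)\to\operatorname{ord}\phi$ as $n\to\infty$. Now (4.3) gives $\operatorname{ord}\phi\ge-w/(p-1)$. ∎

## 5. Rankin–Selberg convolutions

Let $T=T_f^*\otimes T_g^*$. Fix a smoothing integer $c_0>1$ prime to $6pN_fN_g$, and let $\Sigma$ be the set of primes dividing $c_0pN_fN_g$.

Here $d=4$ and $r=2$, and the Hodge–Tate weights are $0$, $k'-1$, $k-1$ and $w=k+k'-2$. The eigenvalues of $\varphi^{-1}$ have complex absolute value $p^{w/2}$, so none is a root of unity. The space $\operatorname{Fil}^0$ is a line. Fix a generator $e_0$ of $\operatorname{Fil}^0_T$.

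For a refinement $\boldsymbol\alpha$, put $\alpha=\alpha_1\alpha_2$. Let $\eta_{\boldsymbol\alpha}$ be the tensor product of the $\varphi$-eigenfunctionals with eigenvalues $\alpha_1^{-1}$ and $\alpha_2^{-1}$. By weak admissibility and the slope conditions, it is non-zero on $\operatorname{Fil}^0$. Normalise it by $\eta_{\boldsymbol\alpha}(e_0)=1$, and put $\mathcal L_{\boldsymbol\alpha}=\mathcal L_{\eta_{\boldsymbol\alpha}}$.

Let $\mathrm{BF}^{\boldsymbol\alpha}_m\in\mathcal H\otimes H_m$ be the $c_0$-smoothed classes of [LZ16, Theorem 5.4.2]. As in [BLLV, §3.4], we modify them so that they satisfy the exact norm relations. The modification takes integral linear combinations, with coefficients independent of $\boldsymbol\alpha$. We use three known properties of these classes.

**(BF1) They satisfy (G).** The construction in [LZ16] uses Proposition 2.3.3 of that paper. It gives cocycles on $G_{\mathbf Q(\mu_{mp^\infty})}$ with values in distributions of order $\operatorname{ord}\alpha$, whose norms are bounded independently of $m$. This is also the source of [LZ16, Theorem 8.1.4(ii)].

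Such a distribution is a series $\sum a_jX^j$ with $|a_j|=O(j^{\operatorname{ord}\alpha})$. So its norm in $R_n[1/p]$ is $O(p^{n\operatorname{ord}\alpha})$. Integrality of a class can be tested on $G_{\mathbf Q(\mu_{mp^\infty})}$, because this normal subgroup contains $\sigma$. This gives (G).

**(BF2) They are killed by $\mathcal L_{\boldsymbol\alpha}$.** This is the local condition of [LZ16, Theorem 7.1.2].

**(BF3) For $\theta$ of conductor $p^n\ge p^2$, the class $\alpha^n\mathrm{BF}^{\boldsymbol\alpha}_m(\theta)$ is integral and independent of $\boldsymbol\alpha$.** The independence is [BLLV, Lemma 3.4.3(i)]. We recall the reason, which also gives the integrality and does not depend on the slopes.

Before modification, this class is the $\theta$-component of an integral geometric class over $\mathbf Q(\mu_{mp^n})$, projected by the two $p$-stabilisation maps. Each of these maps is $\operatorname{pr}_1$ minus a multiple of $\operatorname{pr}_2$, where $\operatorname{pr}_2$ is the degeneracy map $z\mapsto pz$. The Galois conjugates of the geometric class are push-forwards along $z\mapsto(z,z+j/mp^n)$.

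After applying $\operatorname{pr}_2$ in either factor, these push-forwards depend only on $j$ modulo $mp^{n-1}$. So $\theta$ kills every term involving $\operatorname{pr}_2$. What remains is the integral term $\operatorname{pr}_1\times\operatorname{pr}_1$.

### Proof of Theorem C

By Theorem B, for each refinement we have $\mathrm{BF}^{\boldsymbol\alpha}=h^{\boldsymbol\alpha}\mathcal L_{\boldsymbol\alpha}(b)$ for a unique $h^{\boldsymbol\alpha}\in\Lambda_\infty[1/p]$. Moreover $\operatorname{ord}h^{\boldsymbol\alpha}\ge-w/(p-1)$. It remains to show that $h^{\boldsymbol\alpha}$ is independent of $\boldsymbol\alpha$.

Let $\theta$ have conductor $p^n\ge p^2$. By (4.2), $\mathcal L(\cdot)(\theta)$ takes values in the line spanned by $\varphi^ne_0$. So $\alpha^n\mathcal L_{\boldsymbol\alpha}(b)(\theta)$ is independent of $\boldsymbol\alpha$. By (BF3), any other refinement $\boldsymbol\beta$ satisfies
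$$(h^{\boldsymbol\alpha}-h^{\boldsymbol\beta})(\theta)\cdot\mathcal L_{\boldsymbol\alpha}(b_m)(\theta)=0\qquad\text{for all }m.$$
Theorem 3.1(i), applied with (4.4), gives $h^{\boldsymbol\alpha}(\theta)=h^{\boldsymbol\beta}(\theta)$. A bounded power series with infinitely many zeros is zero, so $h^{\boldsymbol\alpha}=h^{\boldsymbol\beta}$. ∎

### Proof of Corollary D

**Part 1.** By §2, the classes $\operatorname{Col}_j(\varpi^tz_m)$ lie in $H_m$. They satisfy the norm relations. By (4.1),
$$\varpi^t\,\mathrm{BF}^{\boldsymbol\alpha}_m=\sum_{j=1}^4\eta_{\boldsymbol\alpha}(\mathbf m_j)\operatorname{Col}_j(\varpi^tz_m).$$

**Part 2.** This follows from (2.2), since $z_1=h_1b_1$.

**Part 3.** The refinement triangulates the Robba-ring $(\varphi,\Gamma)$-modules $D_f$ and $D_g$. Let $D_f^\pm$ and $D_g^\pm$ denote the rank-one submodules ($+$) and quotients ($-$). The module $\widetilde H^2$ is the second cohomology of
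$$\widetilde C=\operatorname{fibre}\big(C_1\otimes\mathcal H\to R\Gamma_{\rm Iw}(D_f^-\otimes D_g)\big).$$
It is the module denoted $\widetilde H^2(\mathbf Q_\infty,V,\mathcal D^{++})$ in [LZ25].

The module $D_f^-\otimes D_g$ has graded pieces $D_f^-\otimes D_g^-$ and $D_f^-\otimes D_g^+$. The regulator of the first piece induces $\mathcal L_{\boldsymbol\alpha}$. Let $\mathcal L'$ be the regulator of the second, normalised by twisting to Hodge–Tate weight zero.

The explicit reciprocity law [LZ16, Theorem B], in the form recalled in [LZ25], says that $\mathcal L'(\mathrm{BF}_1^{\boldsymbol\alpha})$ is a unit times $L_p$. Here $L_p$ is the $p$-adic Rankin–Selberg $L$-function multiplied by the usual smoothing factor in $c_0$.

After twisting to weight zero, the Frobenius eigenvalues of the two pieces have complex absolute values $p^{-w/2}$ and $p^{(k'-k)/2}$. So neither is a non-negative power of $p$. For such a rank-one module, $H^2_{\rm Iw}$ vanishes. The kernel and cokernel of its regulator are either both zero, or both one-dimensional and supported at the same character. These facts are Perrin-Riou's exact sequence; see [Na, §3].

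Each of the two regulators therefore identifies the inverse determinant of Iwasawa cohomology with $\mathcal H$. So the map $y_1\wedge y_2\mapsto\mathcal L'(\mathcal L_{\boldsymbol\alpha}(y_1\wedge y_2))$ does the same for $D_f^-\otimes D_g$.

Up to a unit, $L_p=h_1\mathcal L'(\mathcal L_{\boldsymbol\alpha}(b_1))$. On a component where this is non-zero, $b_1$ generates $\det^{-1}C_1$, and $\widetilde C$ is generically acyclic. Its $H^1$ embeds in the torsion-free module $\mathcal H\otimes H_1$, so it vanishes. Its $H^3$ vanishes because the local $H^2_{\rm Iw}$ does. Taking determinants at each maximal ideal gives
$$\operatorname{char}_{\mathcal H}\widetilde H^2=\mathcal L'(\mathcal L_{\boldsymbol\alpha}(b_1))\,\mathcal H .$$
Multiplying by $h_1$ proves the claim.

**Part 4.** For $(k+k')/2<s\le k-1$, the point $s$ is critical and lies in the region where the Euler product converges absolutely. The interpolation factors and the smoothing factor are non-zero there, as one sees from complex absolute values. So $L_p$ is non-zero at the character corresponding to $V(1-s)$, and at all its finite-order twists. Hence $L_p$, and therefore $z_1$, is non-zero on every component.

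By Part 3, the specialisation of $\widetilde C$ at $V(1-s)$ is acyclic. There $D_f^+\otimes D_g$ is a Panchishkin submodule, and no Frobenius eigenvalue equals $1$ or $p^{-1}$. By [Po, §3], the specialised complex computes $H^1_{\rm f}(\mathbf Q,V(1-s))$ and the dual of $H^1_{\rm f}(\mathbf Q,V^*(s))$. Both groups therefore vanish. ∎
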